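\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amssymb,url}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\term}[1]{{\bf #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EX}{\mathsf{E}}
\newcommand{\TM}{\mathsf{T}}
\newcommand{\Cl}{\mathrm{Cliff}}
\newcommand{\Alg}{\mathfrak{A}}
\newcommand{\gap}{\mathfrak{g}}
\newcommand{\Fo}{\mathcal{F}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Do}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ji}{J^{\mathrm{in}}}
\newcommand{\Jo}{J^{\mathrm{out}}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cor}[1]{\langle #1\rangle_L}
\newcommand{\uz}{\underline{z}}

\begin{document}

\title[Scaling limits of Ising boundary interactions]{Ising boundary conformal field theory:\\ Classification of the scaling limits of boundary interactions}
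\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boundary conformal field theory predicts that every local boundary condition of a critical model becomes conformally invariant at large distances, and that the Ising model has only three possible limits: plus, minus, and free. We prove this for the critical square lattice Ising model in the half-plane, coupled along its boundary to an arbitrary reversible finite state Markov chain with positive weights. No smallness, monotonicity, spin flip symmetry or exact solvability of the boundary interaction is assumed. All spin correlation functions converge, and the limits are those of one of Cardy's three boundary conditions. The main step is a general result about a finite quantum impurity coupled with any strength to any number of free fermion channels, as in the multichannel Kondo model: all low energy limit points of the scattering operator satisfy Cardy's condition $T=\overline T$ and are M\"obius invariant. The Ising model is reduced to this setting through its transfer matrix.
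\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Critical Ising model with a boundary interaction}

Ameen, Kyt\"ol\"a and Park~\cite{AKP} proved the convergence of the fusion coefficients of the critical Ising model with locally monochromatic boundary conditions, as a step towards recovering a boundary conformal field theory (CFT) from the lattice. They stress that any statement of this kind depends on which boundary conditions are allowed. The present article determines that dependence in the half-plane, for a general class of boundary conditions to which discrete holomorphicity does not apply.

Place spins $\sigma_{x,y}=\pm1$ at the sites with $x\ge1$, $y\in\Z$. At each site $(0,y)$ place a variable $s_y$ with values in a finite set $\Sigma$. A \term{boundary interaction} is a pair of functions
\[
a\colon\Sigma\times\{\pm1\}\to(0,\infty),\qquad b\colon\Sigma\times\Sigma\to(0,\infty),\qquad b(s,s')=b(s',s).
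\]
Configurations have the formal weight
\begin{equation}\label{eq:weight}
\prod_y b(s_y,s_{y+1})\,a(s_y,\sigma_{1,y})\;\prod_{z\sim z'}e^{\beta\sigma_z\sigma_{z'}},\qquad \beta=\tfrac12\log(\sqrt2+1).
\end{equation}
By letting $s_y$ record the spins of several columns, one obtains every modification of the Ising Hamiltonian in a boundary layer of finite depth which couples at most two consecutive rows and is invariant under vertical translations and reflection. Strong multi-spin terms, frustration, competing magnetic fields and additional degrees of freedom are all allowed.

Our main result, Theorem~\ref{thm:main}, is the following. \emph{For every boundary interaction there is a label $\star\in\{+,-,\free\}$ such that, for all $n$ and all distinct points $z_1,\dots,z_n$ of the right half-plane,
\[
\lim_{L\to\infty}L^{n/8}\;\EX\big[\sigma_{\lfloor Lz_1\rfloor}\cdots\sigma_{\lfloor Lz_n\rfloor}\big]=\mathcal C^\star(z_1,\dots,z_n),
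\]
where $\mathcal C^\star$ is the conformally covariant spin correlation function with plus, minus, or free boundary conditions.} In particular, no fine tuning of $a$ and $b$ can produce a new boundary critical point, a mixture of the known ones, or an oscillation between them.

\subsection{Conformal boundary conditions and quantum impurities}

A boundary condition of a CFT is called conformal if the two chiral components of the stress tensor agree on the boundary, $T=\overline T$~\cite{Car84}. Cardy~\cite{Car89} found the three elementary solutions for the Ising CFT. To apply this classification to a given microscopic boundary, one assumes that renormalization drives it to a solution of $T=\overline T$. The same assumption is the starting point of the theory of the Kondo effect by Affleck and Ludwig~\cite{AL}. There the direction along the boundary is time, and the boundary is a quantum impurity at the end of a lead.

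Our second result, Theorem~\ref{thm:cardy}, derives the condition $T=\overline T$ for free fermion leads. Let $S_L$ be the operator which compares incoming and outgoing excitations of wavelength $L$. \emph{For any finite impurity, any number of channels, any local interaction and any even ground state, every limit point of $S_L$ as $L\to\infty$ commutes with the stress tensor and is M\"obius invariant.}

The reason is that a finite impurity cannot remember a long wavelength excitation which has passed it. The energy stored near the impurity therefore becomes, in the limit, a field of dimension one that is local relative to the incoming fermions. The quadratic part of such a field is a current. The difference $T-\overline T$ is the time derivative of the stored energy, and derivatives of currents are orthogonal to $T$. Since $T$ and $\overline T$ have the same norm, they coincide.

\subsection{Related work and original contribution}

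The convergence of spin correlations with plus, minus and free boundary conditions is due to Chelkak, Hongler and Izyurov~\cite{CHI15,CHI21}, and we use it as an input. A uniform boundary field is exactly solvable~\cite{MW}. Non-integrable models with boundaries have been treated when the perturbation is small: see~\cite{CGG} for boundary spins and~\cite{OAI} for bulk correlations. Those works perturb the bulk, which we do not. Our boundary interaction, on the other hand, need not be close to any solvable one.

In physics, the usual argument for conformal invariance at a boundary is the $g$-theorem~\cite{FK,CST}; see also~\cite{Nak}. It starts from an exactly conformal bulk, and it needs a lower bound on the boundary entropy as a further hypothesis~\cite[Appendix~D.2]{HOW}. The general question of whether boundary flows reach conformal fixed points is described as open in~\cite{Imp}. Our argument uses no entropy and starts from the lattice.

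Several tools are borrowed. M{\o}ller morphisms for impurities go back to Hepp~\cite{Hep} and Robinson~\cite{Rob}, and they resemble the endomorphisms of Longo and Witten~\cite{LW}. The pull-through formula and localization in Fock space are standard in field theory~\cite{DG}. That locality forces form factors to be polynomial is a classical idea~\cite{Eps}. The coupling in Section~\ref{sec:lattice} is a form of disagreement percolation~\cite{BM}, based on the crossing estimates of~\cite{DHN}. The Clifford algebra formulation of the transfer matrix is Kaufman's~\cite{Kau}. The new ingredients are the loss of memory (Proposition~\ref{prop:memory}), its use to derive $T=\overline T$, and the passage between this real time statement and the lattice spin correlations.

\subsection{Organization of this work}

Section~\ref{sec:lattice} proves a mixing estimate for the lattice model. Section~\ref{sec:impurity} introduces impurity systems and their asymptotic fields, and Section~\ref{sec:scattering} studies their scaling limits. These two sections do not involve the Ising model. Section~\ref{sec:transfer} shows that the transfer matrix of~\eqref{eq:weight} defines an impurity system with one channel. Section~\ref{sec:spins} contains the proof of the main result.

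We write $\OO(r^{-\infty})$ for a quantity that decays faster than every power of $r$. Constants may depend on the interaction.

\section{The lattice model and its mixing}\label{sec:lattice}

In this section we construct the infinite volume measure and show that distant spins decorrelate. This will exclude mixtures of boundary conditions in the scaling limit.

\subsection{Mixing near the boundary}

Let $\Lambda_R=\{0,\dots,R\}\times\{-R,\dots,R\}$.

\begin{prop}\label{prop:mixing}
There are $C,\eta>0$ such that for $1\le r\le R$ and any two configurations outside $\Lambda_R$, the conditional laws on $\Lambda_r$ defined by~\eqref{eq:weight} differ by at most $C(r/R)^\eta$ in total variation.
\end{prop}

\begin{proof}
Expand the weights as
\[
e^{\beta\sigma\sigma'}=e^{-\beta}+(e^\beta-e^{-\beta})1_{\sigma=\sigma'},\qquad b=\min b+(b-\min b),
\]
and call an edge closed if its first, constant, term is chosen. Regard $(0,y)$ and $(1,y)$ as one vertex, so that consecutive such vertices are joined by one bulk edge and one boundary edge.

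Define a comparison measure $\phi$ as follows. The bulk edges follow the critical FK-Ising measure with the column $x=1$ and the complement of $\Lambda_R$ wired together. The boundary edges are closed independently with probability $c_0=\min b/\max b$.

In our model, given all site variables, the edges are independent and each boundary edge is closed with probability at least $c_0$. Given the variables in the columns $0$ and $1$ and the boundary edges, the bulk edges have the law $\phi$ conditioned on a decreasing event, namely that no open path joins two opposite prescribed spins. Suppose now that the same edges have been revealed in the model and in $\phi$, and that those open in the model are open in $\phi$. By the FKG inequality, any further edge is at most as likely to be open in the model as in $\phi$.

Reveal the $\phi$-cluster of the complement of $\Lambda_R$ edge by edge, following open edges and ignoring the wiring. Use the same uniform random variables for $\phi$ and for both copies of the model. At the end, all edges leaving the cluster are closed in both copies. The two conditional laws on the remaining vertices then coincide. The total variation distance is thus at most the $\phi$-probability that the cluster meets $\Lambda_r$.

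By~\cite[Theorem~1]{DHN}, primal and dual crossings of rectangles of bounded aspect ratio have probabilities bounded below, uniformly in the boundary conditions. So each dyadic half-annulus, whatever the edges outside it, contains with probability at least $c$ a dual path which surrounds the inner half-box and has both ends next to the column $x=1$. Closing two more edges at each end blocks the cluster, and under $\phi$ these four edges are independent of all others. Multiplying over the half-annuli gives the claim.
\end{proof}

Consequently there is a unique Gibbs measure, with expected value $\EX$. It is invariant under vertical translations, and it is the limit of the measures on strips of increasing width.

\subsection{Spin correlation functions}

Let $\uz=(z_1,\dots,z_n)$ be distinct points with $\re z_j>0$. A \term{lattice approximation} of $\uz$ is a family of sites $z^L_j$ with $z_j^L/L\to z_j$, such that points with equal imaginary parts are placed on the same row. Taking integer parts of both coordinates of $Lz_j$ is an example. We write
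\[
\cor{\uz}=L^{n/8}\,\EX\big[\sigma_{z_1^L}\cdots\sigma_{z_n^L}\big].
\]

We use the following result of~\cite{CHI15,CHI21}. In a bounded simply connected domain with plus or with free boundary conditions, the spin correlations renormalized as above converge to explicit conformally covariant functions, uniformly when the points stay away from each other and from the boundary.

By monotonicity in the boundary spins, this implies that for any square $Q$ of radius $m$ centered at $z$ and contained in $\{x\ge2\}$,
\begin{equation}\label{eq:onearm}
\big|\EX[\sigma_z\mid\text{configuration outside }Q]\big|\le Cm^{-1/8}.
\end{equation}
Replace each spin by such a conditional expectation, using well separated squares of size comparable to $L$. Proposition~\ref{prop:mixing} then gives, for large $s$ and $L$,
\begin{equation}\label{eq:cluster}
\big|\cor{\uz\cup(\uz'+is)}-\cor{\uz}\cor{\uz'}\big|\le Cs^{-\eta},
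\end{equation}
where the approximation of $\uz'$ is shifted by $\lfloor sL\rfloor$ rows.

If $\Sigma$ is a single point, the choices $a=e^{\beta\sigma}$, $a=e^{-\beta\sigma}$ and $a=1$ give the plus, minus and free boundary conditions. Comparing the half-plane with large rectangles in the same way, we see that in these three cases $\cor{\uz}$ converges to the half-plane function $\mathcal C^\star(\uz)$ of~\cite{CHI15,CHI21}. We have $\mathcal C^+(z)=\mathrm{const}\cdot(\re z)^{-1/8}>0$ and $\mathcal C^-=(-1)^n\mathcal C^+$, while $\mathcal C^\free$ vanishes for odd $n$. By~\eqref{eq:cluster}, we may fix a pair of points $\underline w$ with
\begin{equation}\label{eq:pair}
\mathcal C^+(\underline w)\ne\mathcal C^\free(\underline w).
\end{equation}

\section{Clifford algebras and impurity systems}\label{sec:impurity}

In this section we define the quantum systems to which our general result applies, and construct their incoming and outgoing fermion fields. For background on operator algebras we refer to~\cite{BR}.

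\subsection{Clifford algebras}

For a complex Hilbert space $\mathfrak k$ with a conjugation, $\Cl(\mathfrak k)$ is the graded $C^*$-algebra with odd generators $\psi(f)$, linear in $f\in\mathfrak k$, and relations
\[
\psi(f)^*=\psi(\bar f),\qquad \psi(f)^*\psi(g)+\psi(g)\psi(f)^*=2\ip fg .
\]
Brackets $[\cdot,\cdot]$ always denote graded commutators. Let $h$ be a self-adjoint operator without kernel that anticommutes with the conjugation. Its \term{vacuum} is the Fock state annihilated by $\psi(f)$ for $f$ in the negative spectral subspace. For orthonormal $f_j$ in that subspace, $\frac12\sum_j\psi(f_j)^*\psi(f_j)$ counts the particles in the modes $f_j$. We use two elementary facts.

\begin{itemize}
\item[(C1)] If an even state has on average at most $\varepsilon$ particles in a set of modes, it is within norm distance $4\sqrt\varepsilon$ of the product of the vacuum of those modes with its restriction to the rest. In particular, a state with finitely many particles on average is normal in the Fock representation.
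\item[(C2)] Let an algebra be generated by two graded commuting subalgebras, and let $\xi$ be a cyclic vector with an even state. If the state of $\xi$ on the first subalgebra is normal in a representation $\pi$, then the whole representation of that subalgebra is contained in a multiple of $\pi$.
\end{itemize}
For (C1), project onto the vacuum of the modes in question. For (C2), note that if $B$ is a homogeneous element of the second subalgebra, the functional of $B\xi$ on the first is dominated by $\|B\|^2$ times that of $\xi$.

Below, the matrix algebra $M_d$ is purely even.

\begin{lem}\label{lem:localize}
Let $e_0,\dots,e_n\in\mathfrak k$ be real and orthonormal, and let $\Pi$ be a real orthogonal projection. For every even $A\in M_d\otimes\Cl(\mathrm{span}\{e_j\})$ there is an even $A'\in M_d\otimes\Cl(\Pi\mathfrak k)$, self-adjoint if $A$ is, such that $\|A'\|\le\|A\|$ and
\[
\|A-A'\|\le2\|A\|\sum_j\|(1-\Pi)e_j\|.
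\]
\end{lem}

\begin{proof}
Take a real orthonormal basis $(v_i)$ of the span of the $(1-\Pi)e_j$. Let $A'$ be the average of $BAB^*$ over all monomials $B$ in the $\psi(v_i)$. This removes from $A$ every term that contains some $\psi(v_i)$.

Each map $B\mapsto\frac12(B\pm\psi(e_j)B\psi(e_j))$, with the sign given by the parity of $B$, is a contraction and moves such a monomial by at most $\|(1-\Pi)e_j\|$. Applying these maps for all $j$ yields an element that commutes with $A$. Hence $\|[A,B]\|$ obeys the asserted bound.
\end{proof}

\subsubsection*{The chiral fermion}

Take $\mathfrak k=L^2=L^2(\R;\C^\nu)$ and $h=-i\partial_x$, and write $\hat f(p)=\int f(x)e^{-ipx}dx$. Denote the Fock space by $\Fo$, its vacuum vector by $\Omega_0$ and the vacuum state by $\omega_0$. A \term{polynomial} is a polynomial in fields $\psi(f)$ with $f\in C_c^\infty$. The dilation $f_L=L^{-1/2}f(\cdot/L)$ induces an automorphism $A\mapsto A_L$. For cutoff functions we use instead $\chi^L=\chi(\cdot/L)$.

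Let $\Do\subset\Fo$ consist of the vectors with finitely many particles whose wave functions are Schwartz functions of the momenta $p_i\ge0$. For real $\chi\in C_c^\infty(\R)$, the \term{stress tensor}
\[
T(\chi)=-\frac i4\sum_{a=1}^\nu\int\chi(x):\!\psi_a(x)\psi_a'(x)\!:dx
\]
is symmetric and continuous on $\Do$, and $i[T(\chi),\psi(f)]=\psi(\chi f'+\frac12\chi'f)$. The two-particle vector $t(\chi)=T(\chi)\Omega_0$ has wave function
\begin{equation}\label{eq:t}
\mathrm{const}\cdot\delta_{ab}\,\frac{p-q}{p+q}\;\widehat{\chi'}(p+q).
\end{equation}
This formula defines $t(\chi)$ whenever $\chi'\in C_c^\infty$. We have $t(1)=0$ and $\|t(\chi^L)\|=\|t(\chi)\|/L$. We need three standard properties.

\begin{itemize}
\item[(F1)] \emph{Reeh--Schlieder property.} The vectors $A\Omega_0$, with $A$ a polynomial supported in a given open interval, are dense in $\Do$ in the Schwartz topology at each particle number. (A tempered distribution supported on a half-line vanishes if its Fourier transform vanishes on an interval.)
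\item[(F2)] \emph{Twisted duality}~\cite{Ara,Foi}. A bounded operator on $\Fo$ which graded commutes with all fields supported outside an interval $I$ belongs to $\Cl(L^2(I))''$.
\item[(F3)] The operators $T(\chi)$ are essentially self-adjoint on $\Do$~\cite{BS}. For $\nu=1$ their exponentials generate the even parts of the algebras $\Cl(L^2(I))''$~\cite{MS,Boc}. They therefore act irreducibly on the even and on the odd subspace of $\Fo$.
\end{itemize}

\subsection{Impurity systems}\label{sub:systems}

Let $\gap$ be a separable Hilbert space with a conjugation, and let $h_\gap$ be a bounded self-adjoint operator on it which anticommutes with the conjugation and has a bounded inverse. For $I\subset\R$ set
\[
\Alg(I)=M_d\otimes\Cl(\gap\oplus L^2(I;\C^\nu)),\qquad\Alg=\Alg(\R).
\]
The free dynamics $\alpha^0_t$ fixes $M_d$, acts by $e^{ith_\gap}$ on $\gap$, and acts by $f\mapsto f(\cdot+t)$ on $L^2$. Particles thus arrive from the left and leave to the right.

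Let $e_0,e_1,\dots\in\gap\oplus L^2$ be real and orthonormal, with $L^2$-components $k_j$. Assume that $\hat k_j\in C_c^\infty(-p_0,p_0)$ for a fixed $p_0$, and that each $C^m$-norm of $\hat k_j$ grows at most polynomially in $j$. An \term{impurity system} with $\nu$ channels is given by an interaction
\begin{equation}\label{eq:V}
V=\sum_nV_n,\qquad V_n\in M_d\otimes\Cl(\mathrm{span}\{e_0,\dots,e_n\}),\qquad\|V_n\|=\OO(n^{-\infty}),
\end{equation}
where the $V_n$ are even and self-adjoint. Its dynamics is
\[
\alpha_t(A)=W_t\,\alpha^0_t(A)\,W_t^*,\qquad \partial_tW_t=iW_t\,\alpha_t^0(V),\quad W_0=1.
\]
Applying Lemma~\ref{lem:localize} to each $V_n$, we find that
\begin{equation}\label{eq:tail}
V\text{ is within }\OO(r^{-\infty})\text{ of an even self-adjoint element of }\Alg([-r,r]).
\end{equation}
Directly from~\eqref{eq:V} we also have
\begin{equation}\label{eq:comm}
\|[V,\psi(f)]\|\le\sum_jc_j|\ip{e_j}f|,\qquad c_j=\OO(j^{-\infty}).
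\end{equation}

We fix an even \term{ground state} $\omega$. Thus $\Alg$ acts on a Hilbert space $\Hi$ with a cyclic vector $\Omega$ representing $\omega$, and $\alpha_t$ is conjugation by $e^{itH}$, where $H\ge0$ and $H\Omega=0$.

\subsubsection*{Lattice leads}

The space $\gap$ serves to include lattice models without any approximation. Consider $M_d\otimes\Cl(\ell^2(\Z_{\ge0}))$ with the standard basis $(e_j)$, a bounded one-particle Hamiltonian $h$, and an interaction of the form~\eqref{eq:V}. Assume the following.
\begin{itemize}
\item[(L)] The spectral subspace of $h$ for $(-p_0,p_0)$ can be identified, respecting $h$ and the conjugation, with that of $-i\partial_x$ in $L^2(\R;\C^\nu)$. The Fourier transforms of the components of the $e_j$ are smooth on $(-p_0,p_0)$, with $C^m$-norms of polynomial growth in $j$.
\end{itemize}
Choose smooth even real functions with $\varphi_1^2+\varphi_2^2=1$, where $\varphi_1$ is supported in $(-p_0,p_0)$ and equals $1$ on $[-p_0/2,p_0/2]$. Let $\gap$ be the spectral subspace $|h|\ge p_0/2$. Then
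\[
f\mapsto\big(\varphi_2(h)f,\;\varphi_1(h)f\big)\in\gap\oplus L^2
\]
is a real isometry which intertwines the free dynamics. It turns $V$ into the interaction of an impurity system. The orthogonal complement of its range evolves freely. Putting that complement in its vacuum extends every even ground state of the lattice model to one of the impurity system.

For example, a half-line tight-binding lead with the Fermi level inside the band has the eigenfunctions $\sin(kx)$, and satisfies (L) with $\nu=2$. Taking finitely many such leads gives the lattice Kondo models with any spin, any number of channels and any couplings.

\subsection{Incoming and outgoing fields}

\begin{prop}\label{prop:moller}
For $A\in\Cl(L^2)$, the norm limits
\[
\Phi(A)=\lim_{t\to-\infty}W_tAW_t^*,\qquad\Psi(A)=\lim_{t\to+\infty}W_tAW_t^*
\]
exist and have the following properties.
\begin{itemize}
\item[(a)] Both $\Phi$ and $\Psi$ intertwine $\alpha^0_t$ with $\alpha_t$. Both pull back the state of any unit vector in $\ker H$ to $\omega_0$.
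\item[(b)] On $\Cl(L^2(-\infty,-r))$ we have $\|\Phi(A)-A\|=\OO(r^{-\infty})\|A\|$. On $L^2(-\infty,-r)$, the map $f\mapsto(\Phi(\psi(f))-\psi(f))\Omega$ has Hilbert--Schmidt norm $\OO(r^{-\infty})$. The same holds for $\Psi$ on $(r,\infty)$.
\item[(c)] There are even unitaries $w_t\in\Alg$, with norm limits $w_\pm$ as $t\to\pm\infty$, such that
\[
\Phi(A)=w_-Aw_-^*\ \text{ on }\Cl(L^2(\R_-)),\qquad\alpha_t\big(\Alg(-\infty,t)\big)=w_t\Alg(\R_-)w_t^*\ \text{ for }t>0.
\]
\end{itemize}
\end{prop}

\begin{proof}
We have $\partial_t(W_tAW_t^*)=iW_t[\alpha^0_t(V),A]W_t^*$. By~\eqref{eq:tail}, $\alpha_t^0(V)$ is within $\OO(r^{-\infty})$ of an even element of $\Alg([-t-r,-t+r])$. This gives the limits for compactly supported $A$, hence for all $A$, and the first bound in (b). By~\eqref{eq:comm}, the Hilbert--Schmidt norm in (b) is at most $\int_0^\infty\sum_jc_j\|1_{|x|>r+t}\,k_j\|\,dt=\OO(r^{-\infty})$.

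The intertwining property follows from $W_tAW_t^*=\alpha_t\alpha^0_{-t}(A)$. It implies that $\Phi(\psi(f))$ and $\Psi(\psi(f))$ lower the energy when $\hat f$ is supported in $\R_-$. They then annihilate $\ker H$, which proves (a).

For (c), use~\eqref{eq:tail} to choose even self-adjoint $\widetilde V_t$, piecewise continuous in $t$, with $\|\widetilde V_t-\alpha^0_t(V)\|=\OO(|t|^{-\infty})$, such that $\widetilde V_t\in\Alg(\R_+)$ for $t<0$ and $\widetilde V_t\in\Alg(\R_-)$ for $t>0$. Solve $\partial_t\widetilde W_t=i\widetilde W_t\widetilde V_t$ with $\widetilde W_0=1$, and put $w_t=W_t\widetilde W_t^*$. Then $\|\partial_tw_t\|$ is integrable, so $w_\pm$ exist. For $t<0$, the unitary $\widetilde W_t$ commutes with $\Cl(L^2(\R_-))$, which gives the first identity. For $t>0$ it belongs to $\Alg(\R_-)=\alpha^0_t(\Alg(-\infty,t))$, which gives the second.
\end{proof}

Suppose that $A$ and $B$ have compact supports, with that of $A$ strictly to the left of that of $B$. Translating a point between them to the origin and using (a) and (b), we get the causality property
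\begin{equation}\label{eq:causal}
\|[\Phi(A_L),\Psi(B_L)]\|\to0\qquad\text{as }L\to\infty.
\end{equation}

By (a), the formulas $\Ji_LA\Omega_0=\Phi(A_L)\Omega$ and $\Jo_LA\Omega_0=\Psi(A_L)\Omega$ define isometries $\Fo\to\Hi$. The \term{scattering operator at scale $L$} is the contraction
\[
S_L=(\Ji_L)^*\Jo_L,\qquad\text{so that}\qquad\ip{A^*\Omega_0}{S_LB\Omega_0}=\omega\big(\Phi(A_L)\Psi(B_L)\big).
\]
It commutes with translations and with the parity, and both $S_L$ and $S_L^*$ fix $\Omega_0$.

Let $\Fo_\gap$ be the Fock space of $h_\gap$, and $H_\gap\ge0$ its free Hamiltonian.

\begin{lem}\label{lem:normal}
The state $\omega$ has on average finitely many particles in $\gap$, and $\Hi=\C^d\otimes\Fo_\gap\otimes\Hi'$. We have
\[
H=V+H_\gap+H',
\]
where $H'$ acts on $\Hi'$, is bounded below, and generates the translations of the chiral fields. The representation of $\Alg(\R_-)$ on $\Hi$ is contained in a multiple of its representation on $\C^d\otimes\Fo_\gap\otimes\Fo$.
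\end{lem}

\begin{proof}
For $f$ in the negative spectral subspace of $h_\gap$ we have $H\psi(f)\Omega+\psi(|h_\gap|f)\Omega=[V,\psi(f)]\Omega$. Hence
\[
\psi(f)\Omega=\int_0^\infty e^{-tH}\,[V,\psi(e^{-t|h_\gap|}f)]\,\Omega\,dt.
\]
By~\eqref{eq:comm} and the invertibility of $h_\gap$, this is a Hilbert--Schmidt function of $f$. The particle number is therefore finite, and (C1) and (C2) give the factorization of $\Hi$. In it, a chiral field is the parity of $\Fo_\gap$ times an operator on $\Hi'$.

The semibounded operator $H-V$ implements $\alpha^0$. It is thus the sum of $H_\gap$ and a semibounded operator $H'$ on $\Hi'$, and its domain is the intersection of their domains.

By Proposition~\ref{prop:moller}(a,c), the cyclic vector $w_-^*\Omega$ induces the vacuum state on $\Cl(L^2(\R_-))$. By (C2), the representation of this algebra on $\Hi$, and hence the one on $\Hi'$, is contained in a multiple of $\Fo$. This gives the last claim.
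\end{proof}

\section{Scaling limits of the scattering operator}\label{sec:scattering}

We now prove that all scaling limits of an impurity system are conformal. All limits in this section are as $L\to\infty$.

\subsection{Loss of memory}

Incoming fields that have not yet arrived commute with the observables near the impurity. The next result says that, between incoming states, so do the fields that have already passed.

\begin{prop}\label{prop:memory}
Let $r>0$, let $f\in C_c^\infty$ be supported outside $[-r,r]$, and let $A,B$ be polynomials. Then
\[
\ip{\Phi(A_L)\Omega}{[X,\Phi(\psi(f_L))]\,\Phi(B_L)\Omega}\to0,
\]
uniformly over homogeneous $X$ in the unit ball of $\Alg([-rL,rL])''$.
\end{prop}

\begin{proof}
The part of $f$ on the left is covered by Proposition~\ref{prop:moller}(b), so let $f$ be supported in $(r,\infty)$. By Kaplansky's density theorem we may take $X\in\Alg(-\infty,rL)$. Apply $\alpha_{rL}$, which preserves $\omega$ and translates $A,B,f$ by $r$ to the left. By Proposition~\ref{prop:moller}(c), it then suffices to treat $f$ supported in $\R_+$ and $X=w_+Yw_+^*$, with $Y$ in the unit ball of $\Alg(\R_-)$.

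By Lemma~\ref{lem:normal}, there is a unit vector $\zeta$ in a multiple of $\C^d\otimes\Fo_\gap\otimes\Fo$ which induces the same state on $\Alg(\R_-)$ as $w_+^*\Omega$. The whole algebra $\Alg$ acts on this multiple. We claim that for all polynomials $A,B$, uniformly in $Y$,
\begin{equation}\label{eq:mirror}
\ip{\Phi(A_L)\Omega}{w_+Yw_+^*\,\Phi(B_L)\Omega}-\ip{A_L\zeta}{YB_L\zeta}\to0 .
\end{equation}
Since $[Y,\psi(f_L)]=0$, the proposition follows by applying~\eqref{eq:mirror} to the pairs $(A,\psi(f)B)$ and $(\psi(f)^*A,B)$.

Suppose first that $A$ and $B$ are supported in $\R_-$. Then $\Phi(A_L)-A_L\to0$ in norm. Also $[w_+,A_L]\to0$, because dilated test functions tend weakly to zero. The same holds for $B$. As $A_L^*YB_L\in\Alg(\R_-)$, the claim follows from the choice of $\zeta$.

For a general polynomial $A$ we have $\|\Phi(A_L)\Omega\|=\|A\Omega_0\|$. We also have $\|A_L\zeta\|\to\|A\Omega_0\|$: normal order $A^*A$, and note that dilated annihilation operators tend strongly to zero. The upper limit of the absolute value of~\eqref{eq:mirror}, uniformly in $Y$, is therefore at most $2\|A\Omega_0\|\,\|B\Omega_0\|$. By sesquilinearity and (F1), the general case follows from the first.
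\end{proof}

\subsection{The energy near the impurity}

Choose a real even Schwartz function $\kappa$ with $\hat\kappa=1$ on $[-p_0,p_0]$, and let $\kappa_x=\kappa(\cdot-x)$. A bounded version of the stress tensor is
\[
\tau(x)=-\frac i4\sum_a:\!\psi_a(\kappa_x)\,\psi_a(\partial_x\kappa_x)\!:\,,\qquad\tau(\chi)=\int\chi(x)\tau(x)\,dx .
\]
The wave function of $\tau(\chi)\Omega_0$ is~\eqref{eq:t} multiplied by $\hat\kappa(p)\hat\kappa(q)$. Let $\vartheta\in C_c^\infty(\R\setminus\{0\})$, and write $\vartheta_\pm=\vartheta1_{\R_\pm}$. Proposition~\ref{prop:moller}(b) gives $\tau(\vartheta^L)=\Phi(\tau(\vartheta_-^L))+\Psi(\tau(\vartheta^L_+))+\OO(L^{-\infty})$. Part (a) then yields, for unit vectors $\xi\in\ker H$,
\begin{equation}\label{eq:tau}
\|\tau(\vartheta^L)\xi\|=\OO(1/L),\qquad L\,\tau(\vartheta^L)\Omega=\Ji_Lt(\vartheta_-)+\Jo_Lt(\vartheta_+)+o(1).
\end{equation}

\begin{lem}\label{lem:energy}
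Assume that $\omega$ is pure on the even subalgebra of $\Alg$. Let $\chi\in C_c^\infty$ be real and equal to $1$ near the origin, and put $\chi_\pm=(1-\chi)1_{\R_\pm}$. There are $c_L\in\R$ such that $E_L=L\,(V+H_\gap+\tau(\chi^L)-c_L)$ satisfies
\[
E_L\Omega=-\Ji_Lt(\chi_-)-\Jo_Lt(\chi_+)+o(1).
\]
\end{lem}

\begin{proof}
Put $Z_L=\tau(\chi^L)-H'$, so that $E_L=L(H+Z_L-c_L)$ on the domain of $H$. Let $\mathcal P$ be the algebra generated by $M_d$, the fields of $\gap$, and the fields $\psi(f)$ with $\hat f\in C_c^\infty(-p_0,p_0)$. For $A\in\mathcal P$ we have
\[
[H',A]=\int[\tau(x),A]\,dx,
\]
as one checks on generators. The norm of $[\tau(x),V_n]$ is at most $C\|V_n\|\sum_{j\le n}(|k_j(x)|+|k_j'(x)|)$. Summing over $n$, we see that $V$ preserves the domain of $H'$, and that
\begin{equation}\label{eq:Zcomm}
\|[Z_L,A]\|\to0\qquad\text{for }A\in\mathcal P\text{ and for }A=V.
\end{equation}

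Let $P$ be the projection onto the even part of $\ker H$, and let $\xi\in P\Hi$. With $\vartheta=\chi(\cdot/2)-\chi$ we have $Z_{2L}-Z_L=\tau(\vartheta^L)$. By~\eqref{eq:tau}, the limit $z_L\xi=\lim_nZ_{2^nL}\xi$ exists. Moreover,
\[
iHZ_L\xi=L^{-1}\tau((\chi')^L)\xi+i[V,Z_L]\xi\to0,
\]
so $z_L\xi\in P\Hi$. Thus $z_L$ is a symmetric operator defined on all of $P\Hi$, and hence bounded. By~\eqref{eq:Zcomm}, it commutes with $PAP$ for even $A\in\mathcal P$.

The chiral fields with momenta outside $(-p_0,p_0)$ commute with $V$, so their annihilation parts vanish on $\ker H$. By normal ordering these fields, we see that $PAP$ for any even $A\in\Alg$ is a norm limit of compressions of even elements of $\mathcal P$. By purity, the operators $PAP$ act irreducibly on $P\Hi$. So $z_L$ is a scalar $c_L$, and
\[
E_L\Omega=-\sum_{n\ge0}L\,\tau(\vartheta^{2^nL})\Omega .
\]
The $n$th term is $\OO(2^{-n})$ uniformly in $L$, and $\sum_nt(\vartheta_\pm^{2^n})=t(\chi_\pm)$. The claim now follows from~\eqref{eq:tau}.
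\end{proof}

\begin{prop}\label{prop:TT}
For every even ground state and every real $\chi\in C_c^\infty$,
\[
\|\Ji_Lt(\chi)-\Jo_Lt(\chi)\|\to0 .
\]
\end{prop}

\begin{proof}
It suffices to show that $\ip{t(\chi)}{(1-S_L)t(\chi)}\to0$. This quantity is bounded, and it is a continuous affine function of $\omega$. The even ground states form a closed face of the set of even states. By Choquet's theorem and dominated convergence, we may assume that $\omega$ is pure on the even subalgebra. We may also pass to a sequence along which $S_L$ has a weak limit $S$.

Since $S$ commutes with translations, the compression of $1-S$ to two particles acts separately at each total momentum $E=p+q$, with norm at most $2$. By~\eqref{eq:t}, there is a function $F_{ab}(p,q)=-F_{ba}(q,p)$ of $p,q>0$ such that, whenever $\chi'\in C_c^\infty$, the two-particle component of $(1-S)t(\chi)$ is $\widehat{\chi'}(p+q)F_{ab}(p,q)$. It satisfies
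\begin{equation}\label{eq:Fbound}
\int_0^E|F_{ab}(p,E-p)|^2\,dp\le CE\qquad\text{for almost all }E>0 .
\end{equation}
We will show that $F$ is constant. It is then an antisymmetric matrix, whereas~\eqref{eq:t} is diagonal in $a,b$, and the proposition follows.

\emph{Step 1: locality of the energy.} Let $f,g\in C_c^\infty(\R\setminus\{0\};\R^\nu)$ have unit norm, and choose $r$ so that they are supported outside $[-r,r]$. Take $\chi$ as in Lemma~\ref{lem:energy}, supported in $(-r,r)$. We claim that the unitary $u=\Phi(\psi(f_L)\psi(g_L))$ satisfies
\begin{equation}\label{eq:Eu}
\ip{E_L\Omega}{u\Omega}-\ip{u^*\Omega}{E_L\Omega}\to0 .
\end{equation}
By~\eqref{eq:tail} and the decay of $\kappa$, a change of norm $\OO(L^{-\infty})$ turns $E_L$ into an even self-adjoint operator $\widetilde E$ affiliated with $\Alg([-rL,rL])''$. By Lemma~\ref{lem:energy}, $\|\widetilde E\Omega\|\le C$. Let $Q$ be the spectral projection for $|\widetilde E|>K$. Proposition~\ref{prop:memory} gives~\eqref{eq:Eu} with $\widetilde E(1-Q)$ in place of $E_L$. Applied to $X=Q$, it also shows that $\|Qu\Omega\|^2$ and $\|Qu^*\Omega\|^2$ are both equal to $\|Q\Omega\|^2+o(1)\le C^2/K^2+o(1)$. The contribution of $\widetilde EQ$ to~\eqref{eq:Eu} is thus at most $2C^2/K+o(1)$. Letting $K\to\infty$ proves the claim.

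\emph{Step 2: the support of $F$ in position space.} By Lemma~\ref{lem:energy} and $t(1)=0$, the weak limit of $(\Ji_L)^*E_L\Omega$ is
\[
v=-t(\chi_-)-St(\chi_+)=t(\chi)+(1-S)t(\chi_+).
\]
This vector is orthogonal to $\Omega_0$. So~\eqref{eq:Eu} says that $\re\ip v{\psi(f)\psi(g)\Omega_0}=0$. The vector $t(\chi)$ has the same property, because $T(\chi)$ commutes with $\psi(f)$ and $\psi(g)$. Therefore
\[
\re\sum_{a,b}\int_0^\infty\!\!\int_0^\infty\overline{\widehat{\chi_+'}(p+q)\,F_{ab}(p,q)}\;\hat f_a(p)\,\hat g_b(q)\,dp\,dq=0 .
\]
Replace $\chi$ by $\chi(\cdot/\varepsilon)$ and let $\varepsilon\to0$. The factor $\widehat{\chi_+'}$ tends boundedly to $1$.

Extend $F$ to the plane by $F(-p,-q)=\overline{F(p,q)}$, and by zero on the two mixed quadrants. By~\eqref{eq:Fbound} this is a tempered distribution. We have shown that its inverse Fourier transform is supported on the axes $\{xy=0\}$.

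\emph{Step 3: conclusion.} A tempered distribution supported on the axes is annihilated by $(xy)^m$ for some $m$. Hence $\partial_p^m\partial_q^mF=0$. The distribution $\partial_p^mF$ is thus a polynomial in $q$. It vanishes for $p>0>q$, so it vanishes for all $p>0$. In the same way $\partial_q^mF=0$ for $q>0$. Therefore $F$ is a polynomial on the positive quadrant. The bound~\eqref{eq:Fbound} for large $E$ forces its degree to be zero.
\end{proof}

\subsection{Cardy's condition}

\begin{thm}\label{thm:cardy}
Consider any even ground state of any impurity system. Let $S$ be a weak limit point of $S_L$ as $L\to\infty$.
\begin{itemize}
\item[(a)] The operator $S$ intertwines the incoming and outgoing stress tensors:
\[
\ip{T(\chi)\xi}{S\xi'}=\ip\xi{ST(\chi)\xi'}\qquad\text{for }\xi,\xi'\in\Do\text{ and real }\chi\in C_c^\infty .
\]
\item[(b)] For polynomials $A,B$ supported in a compact interval, the limit correlation $\ip{A^*\Omega_0}{SB\Omega_0}$ is invariant under all orientation preserving M\"obius maps of the line without a pole on that interval. The maps act on test functions as on half-densities.
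\item[(c)] If $\nu=1$, then $S$ is the identity on the even subspace of $\Fo$, and a number $R\in[-1,1]$ on the odd subspace.
\end{itemize}
\end{thm}

\begin{proof}
(a) By (F1) we may take $\xi=A\Omega_0$ and $\xi'=B\Omega_0$, with $A$ supported strictly to the left of the support of $\chi$ and $B$ strictly to the right. Write $t=t(\chi)$. The two sides are the limits of
\[
\ip{\Phi(A_L)\Ji_Lt}{\Psi(B_L)\Omega}\qquad\text{and}\qquad\ip{\Phi(A_L)\Omega}{\Psi(B_L)\Jo_Lt}.
\]
Smoothing the fields in $T(\chi)$ with a narrow compactly supported mollifier gives a bounded even self-adjoint element $T^\varepsilon$, supported between $A$ and $B$, with $\|T^\varepsilon\Omega_0-t\|\le\varepsilon$. By Proposition~\ref{prop:TT}, both $\Ji_Lt$ and $\Jo_Lt$ are within $\varepsilon+o(1)$ of $\Psi(T^\varepsilon_L)\Omega$. The operator $\Psi(T^\varepsilon_L)$ commutes with $\Psi(B_L)$, and by~\eqref{eq:causal} it asymptotically commutes with $\Phi(A_L)$. The two limits thus differ by $\OO(\varepsilon)$.

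(b) Let $A,B$ be homogeneous and supported in a bounded open interval $I$. Let $\widehat B$ be a weak limit point of $(\Ji_L)^*\Psi(B_L)\Ji_L$ along the given sequence. Then $SB\Omega_0=\widehat B\Omega_0$, and Proposition~\ref{prop:TT} gives $SBt=\widehat Bt$.

By~\eqref{eq:causal}, $\widehat B$ graded commutes with the fields to the left of $I$. It also does so with the fields to the right. Indeed, after a translation $I=(0,r)$ and $\Psi(B_L)=B_L+o(1)$, so that Proposition~\ref{prop:memory} applies. By (F2), $\widehat B\in\Cl(L^2(I))''$.

Let $\chi$ be a polynomial of degree at most two near $\overline I$. The M\"obius invariance of $\omega_0$ gives $\ip t{X\Omega_0}=\ip{\Omega_0}{Xt}$ for all $X\in\Cl(L^2(I))''$. With $\delta=i[T(\chi),\cdot\,]$, part (a) yields
\[
\ip{(\delta A)^*\Omega_0}{SB\Omega_0}+\ip{A^*\Omega_0}{S(\delta B)\Omega_0}=i\ip t{A\widehat B\Omega_0}-i\ip{\Omega_0}{A\widehat Bt}=0 .
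\]
Integrating along the flows of the vector fields $1$, $x$ and $x^2$ proves (b).

(c) By (a) and (F3), $S$ commutes with all $e^{iT(\chi)}$. It is thus a scalar on each parity subspace, and the even scalar is $1$ because $S\Omega_0=\Omega_0$. Finally, take real $f$ supported to the left of a real $g$, with $\omega_0(\psi(f)\psi(g))\ne0$. This number is imaginary, and by~\eqref{eq:causal} so is $R$ times it. Hence $R$ is real.
\end{proof}

\subsection{Convergence in norm for one channel}

Spins are not polynomials of bounded degree in the fermions, so we need a stronger form of convergence. Let $\omega_0^-$ be the vacuum composed with the automorphism induced by $f(x)\mapsto\mathrm{sgn}(x)f(x)$, and put
\[
\omega_{[R]}=\tfrac{1+R}2\,\omega_0+\tfrac{1-R}2\,\omega_0^- .
\]

\begin{prop}\label{prop:norm}
Let $\nu=1$, and suppose that $S_L$ converges weakly along a sequence, with $R$ as in Theorem~\ref{thm:cardy}(c). Then for every compact $I\subset\R\setminus\{0\}$, the states $\omega^L(A)=\omega(A_L)$ on $\Cl(L^2(I))$ converge in norm to $\omega_{[R]}$ along this sequence.
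\end{prop}

\begin{proof}
For $A$ supported in $\R_-$ and $B$ in $\R_+$, Proposition~\ref{prop:moller}(b) gives
\[
\omega^L(AB)\to\ip{A^*\Omega_0}{SB\Omega_0}=\omega_{[R]}(AB).
\]
This is weak convergence. Choose smooth real functions with $\chi^2+\tilde\chi^2=1$, where $\chi\in C_c^\infty(\R\setminus\{0\})$ equals $1$ on $I$. Let $\rho^L$ be the pullback of the product of $\omega^L$ and $\omega_0$ under the isometry $f\mapsto(\chi f,\tilde\chi f)$. The states $\rho^L$ converge weakly, and they agree with $\omega^L$ on $\Cl(L^2(I))$.

Let $(f_j)$ be an orthonormal basis of the functions with negative momenta. By Proposition~\ref{prop:moller}(a,b), the number of particles of $\rho^L$ in the modes $j>n$ is at most
\[
C\sum_{j>n}\Big(\|\psi(\chi1_{\R_-}f_j)\Omega_0\|^2+\|\psi(\chi1_{\R_+}f_j)\Omega_0\|^2+\|\psi(\tilde\chi f_j)\Omega_0\|^2\Big)+o(1).
\]
The series converges. Indeed, for a smooth function equal to a constant outside a compact set, the part of the multiplication operator that maps negative to positive momenta is Hilbert--Schmidt. By (C1), for large $n$ and $L$ the state $\rho^L$ is close to the product of a vacuum with its restriction to a fixed finite-dimensional algebra. These restrictions converge, so $(\rho^L)$ is a Cauchy sequence in norm.
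\end{proof}

\section{Ising model and the transfer matrices}\label{sec:transfer}

We return to the model~\eqref{eq:weight}. We show that the logarithm of its transfer matrix along the boundary is the Hamiltonian of a lattice lead with an impurity.

\subsection{Transfer matrix formalism in the strip}

Consider the vertically infinite strip $0\le x\le\ell$, with a free right boundary. Let $X_x,Z_x$ be the Pauli matrices of the columns $1\le x\le\ell$, where $Z_x$ is the spin, and put $Z_0=1$. At the critical point the transfer matrix with a plus left boundary is, up to a constant factor,
\[
\TM_0=\TM_{\rm hor}^{1/2}\,\TM_{\rm ver}\,\TM_{\rm hor}^{1/2},\qquad\TM_{\rm hor}=e^{\beta\sum_{x=0}^{\ell-1}Z_xZ_{x+1}},\qquad\TM_{\rm ver}=e^{\beta\sum_{x=1}^\ell X_x}.
\]
The transfer matrix of~\eqref{eq:weight} is $D^{1/2}(b\otimes\TM_0)D^{1/2}$, where $D=a(s,Z_1)e^{-\beta Z_1}$. It is symmetric and has positive entries.

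The matrix $b$ may be singular. Let $\C^d\subset\C^\Sigma$ be its range, and $b_0$ its restriction to the range. Write the polar decomposition of the restriction of $D^{1/2}$ to $\C^d\otimes\C^2$ as $JY$. Here $J$ is an isometry, $Y$ is positive and invertible, and both commute with all $Z_x$. The transfer matrix then equals $J\TM J^*$, where
\[
\TM=Y(b_0\otimes\TM_0)Y
\]
is invertible and self-adjoint. Spin correlations can be computed from $\TM$ and its Perron--Frobenius vector $\Omega_\ell$. Define
\[
H_\ell=-\log|\TM|,\qquad H^0_\ell=-\log\TM_0,\qquad V^{(\ell)}=H_\ell-H^0_\ell .
\]

\subsubsection*{Clifford generators}

With $\gamma_j=\psi(e_j)$, the formulas
\[
Z_xZ_{x+1}=i\gamma_{2x}\gamma_{2x+1},\qquad X_x=i\gamma_{2x-1}\gamma_{2x}
\]
identify the matrix algebra of a row with the even part of $M_d\otimes\Cl(\C^{2\ell+1})$. The Hamiltonian $H_\ell^0$ is quadratic~\cite{Kau}, so that $[H^0_\ell,\psi(f)]=\psi(hf)$ for a matrix $h$. Conjugating the generators by the factors of $\TM_0$, one finds in the basis $(i^je_j)$ that
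\begin{equation}\label{eq:eh}
e^h=\mathsf A^{1/2}\,\mathsf B\,\mathsf A^{1/2}.
\end{equation}
Here $\mathsf A$ consists of the blocks $\left(\begin{smallmatrix}\sqrt2&1\\1&\sqrt2\end{smallmatrix}\right)$ on the pairs $(2x,2x+1)$, and $\mathsf B$ of the same blocks on the pairs $(2x-1,2x)$. Each is the identity on its unpaired index. Thus $e^h$ is a band matrix with spectrum in $[e^{-4\beta},e^{4\beta}]$. By polynomial approximation, the matrix elements of an analytic function of $h$ decay exponentially away from the diagonal, and those of a smooth function decay faster than any power, uniformly in $\ell$.

\subsection{Locality of the boundary term}

\begin{lem}\label{lem:V}
Uniformly in $\ell$, we have $\|V^{(\ell)}\|\le C$ and $\|[V^{(\ell)},\gamma_j]\|\le Ce^{-cj}$.
\end{lem}

\begin{proof}
The operators $Y$ and $b_0$ are even and involve only $M_d$, $\gamma_0$ and $\gamma_1$. By~\eqref{eq:eh}, conjugating a fixed local element a fixed number of times by $\TM^{\pm1}$ or $\TM_0^{\pm1}$ gives a local element that does not depend on large $\ell$. In particular $\TM^{2}\TM_0^{-2}$ and $\TM^{-2}\TM_0^{2}$ are uniformly bounded. The norm of $e^{-zH_\ell}e^{zH^0_\ell}$ depends only on $\re z$, so the three lines theorem bounds it for $|\re z|\le2$. Cauchy's estimate for the derivative at $z=0$ bounds $V^{(\ell)}$.

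Let $\mathcal L=[H_\ell,\cdot\,]$, so that $e^{2\mathcal L}(A)=\TM^{-2}A\TM^2$. By the same observation, there are a fixed $j_0$ and fixed local elements $R_i$ such that
\[
e^{2\mathcal L}\psi(f)-\psi(e^{2h}f)=\sum_{i\le j_0}f_iR_i ,
\]
and the elements $\cosh(2\mathcal L)R_i$ are uniformly bounded. The function
\[
G(u,z)=\frac{u-z}{(e^{2u}-e^{2z})\cosh2u}
\]
is holomorphic for $|\im u|,|\im z|<\frac12$, and it decays exponentially in $|\re u|$ for bounded $z$. Its Fourier transform in $u$ is therefore integrable. Since $e^{it\mathcal L}$ is an isometry, $G(\mathcal L,z)$ is bounded on the algebra, uniformly in $\ell$ and in $z$ on a fixed thin contour around $[-4\beta,4\beta]$. On such a contour,
\[
[V^{(\ell)},\psi(f)]=\frac1{2\pi i}\oint G(\mathcal L,z)\sum_{i\le j_0}\big((z-h)^{-1}f\big)_i\,\cosh(2\mathcal L)R_i\;dz .
\]
Indeed, if $hf=z_0f$ then both sides equal $(\mathcal L-z_0)\psi(f)$. For $f=e_j$ the resolvent entries are $\OO(e^{-cj})$, which gives the second bound.
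\end{proof}

Averaging $V^{(\ell)}$ over conjugations by the $\gamma_j$ with $j>n$ removes these generators, and changes $V^{(\ell)}$ by at most $Ce^{-cn}$. Along a subsequence of widths, $V^{(\ell)}$ thus converges in norm to an interaction $V$ of the form~\eqref{eq:V}, with $\|V_n\|\le Ce^{-cn}$. The matrices $h$ converge strongly to the operator~\eqref{eq:eh} on $\ell^2(\Z_{\ge0})$, so the dynamics converge in norm on every local element.

Extend the state of $\Omega_\ell$ by zero to the odd elements. Along a further subsequence these states converge to an even ground state $\omega$ of the limit dynamics. We fix such a subsequence. The real time correlation functions converge along it, and by Vitali's theorem so do their bounded analytic continuations.

\subsection{The low energy spectrum of the lead}

\begin{lem}\label{lem:lead}
For small $p_0$, the operator $h$ on $\ell^2(\Z_{\ge0})$ satisfies \textup{(L)} with $\nu=1$. The resulting functions $k_j$ have $L^2$-norm $\OO(j^{-\infty})$ outside $\{j/8\le|x|\le2j\}$.
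\end{lem}

\begin{proof}
Put $\lambda=e^p$. Then $e^h-\lambda=\mathsf A^{1/2}\mathsf P\mathsf A^{1/2}$, where $\mathsf P=\mathsf B-\lambda\mathsf A^{-1}$ is symmetric and tridiagonal. Its off-diagonal entries are $\lambda,1,\lambda,1,\dots$, and its diagonal entries for $j\ge1$ equal $-\mu$, where $\mu=\sqrt2(\lambda-1)$. The equations $(\mathsf Py)_j=0$ for $j\ge1$ read
\[
\begin{pmatrix}y_{2x+3}\\y_{2x+2}\end{pmatrix}=-M\begin{pmatrix}y_{2x+1}\\y_{2x}\end{pmatrix},\qquad M=\begin{pmatrix}\frac{1-\mu^2}\lambda&\mu\\-\mu&\lambda\end{pmatrix}=1+p\begin{pmatrix}-1&\sqrt2\\-\sqrt2&1\end{pmatrix}+\OO(p^2).
\]
We have $\det M=1$ and $\mathrm{tr}\,M=4-2\cosh p$. The eigenvalues are thus $e^{\pm iq(p)}$, where $q(p)=2\arcsin\sinh(p/2)$. The last matrix displayed is real and has eigenvalues $\pm i$. So $M$ has eigenvectors which are analytic near $p=0$, and which at $p=0$ are independent and not proportional to real vectors. They give solutions
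\[
y^\pm_{2x+\epsilon}=(-1)^xe^{\pm iq(p)x}\,v^\pm_\epsilon(p),\qquad\epsilon=0,1.
\]
The solution $y$ of all the equations $\mathsf Py=0$ with $y_0=1$ is an analytic combination of $y^\pm$, and it is real for real $p$.

For small $p$ with $\im p>0$ the solution $y^+$ decays. Hence $(\mathsf P^{-1})_{ij}=y_iy_j^+/W$ for $i\le j$, where $W=(\mathsf Py^+)_0$. At $p=0$ the sequence $y^+$ is not proportional to a real one, so $W(0)\ne0$. For small real $p$ the sequence $\im(y^+/W)$ is annihilated by $\mathsf P$. It therefore equals $\rho(p)y$ with $\rho$ analytic, and $\rho(0)\ne0$ for the same reason.

By Stone's formula, the spectral measure of $h$ near zero has matrix density $\pi^{-1}e^p\rho(p)\,u_i(p)u_j(p)$, where $u=\mathsf A^{-1/2}y$. At $p=0$ we have $y_1=\sqrt2-1<\coth\beta$, so $u_0(0)>0$. The spectral subspace is thus identified with $L^2(-p_0,p_0)$ in such a way that $e_0$ corresponds to a positive function. Since $e_0$ is real and $h$ anticommutes with the conjugation, this function is even and the identification respects the conjugations.

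The vector $e_{2x+\epsilon}$ corresponds to a combination of $e^{\pm iq(p)x}$ with coefficients that are analytic uniformly in $x$. This proves (L). For $p_0$ so small that $\frac12\le q'\le2$, the bound on $k_j$ follows by repeated integration by parts.
\end{proof}

By Section~\ref{sub:systems}, every boundary interaction now gives an even ground state of an impurity system with one channel. The space $\gap$ and the vectors $e_j$ are the same for all of them.

\subsection{Comparison of boundary interactions}

Consider three boundary interactions, with ground states $\omega^{(1)},\omega^{(2)},\omega^{(3)}$. Let $L\to\infty$ along a sequence for which all three scattering operators converge, and let $R_1,R_2,R_3$ be the numbers in Theorem~\ref{thm:cardy}(c). Let $\mu_1,\mu_2,\mu_3\in\R$ satisfy
\begin{equation}\label{eq:mu}
\sum_k\mu_k=0,\qquad\sum_k\mu_kR_k=0 .
\end{equation}

\begin{prop}\label{prop:compare}
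For every $K>1$, the norm of the functional $\sum_k\mu_k\omega^{(k)}$ on the spin flip invariant operators of the columns $L/K\le x\le KL$ tends to zero.
\end{prop}

\begin{proof}
Let $\varepsilon>0$. The vectors $1_{h\le-p_0/2}\,e_i$ span a dense subspace of the negative spectral subspace of $\gap$. Let $\gap_0$ be spanned by finitely many of them and their conjugates. By Lemma~\ref{lem:normal}, we can choose $\gap_0$ so that each of the three states has at most $\varepsilon$ particles in $\gap\ominus\gap_0$. The function $\varphi_21_{\R_-}$ is smooth, so the component of $e_j$ in $\gap_0$ is $\OO(j^{-\infty})$.

An operator $A$ as in the statement, with $\|A\|\le1$, is even and involves only the $\gamma_j$ with $L/K\le j\le2KL$. By Lemmas~\ref{lem:localize} and~\ref{lem:lead}, it is within $\OO(L^{-\infty})$ of an element $A'$ of the unit ball of
\[
\Cl\big((\gap\ominus\gap_0)\oplus L^2(LI)\big),\qquad I=\{1/(8K)\le|x|\le2K\}.
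\]
By (C1) and Proposition~\ref{prop:norm}, the restriction of $\omega^{(k)}$ to this algebra is within $4\sqrt\varepsilon+o(1)$ of the product of the vacuum of $\gap\ominus\gap_0$ with the dilated state $\omega_{[R_k]}$. This product is an affine function of $R_k$, so the combination~\eqref{eq:mu} of the three products vanishes.
\end{proof}

\section{Scaling limits of spin correlations}\label{sec:spins}

Proposition~\ref{prop:compare} concerns bounded operators on one row. We first extend it to renormalized spins on different rows, and then combine it with mixing.

\subsection{Continuation from real to imaginary time}

\begin{prop}\label{prop:spins}
In the setting of~\eqref{eq:mu}, we have $\sum_k\mu_k\cor{\uz}^{(k)}\to0$ for every configuration $\uz$ with an even number $n$ of points and every lattice approximation of it.
\end{prop}

\begin{proof}
Let $y_1<\dots<y_m$ be the rows that contain the points. Let $O_i$ be the product of the $n_i$ spin operators in the row $y_i$. The differences $(y_{i+1}-y_i)/L$ have positive limits. Below, $\varepsilon>0$ is small and $K$ is large, depending on $\uz$ and on the three models.

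\emph{Step 1: real time locality.} As spin chain Hamiltonians, $H_\ell$ and their limit have interactions that decay exponentially in the diameter of the support. All terms of $V^{(\ell)}$ and of $V$ are attached to the boundary. The Lieb--Robinson bound~\cite{NSY} states that for such interactions, $\alpha_t(O)$ differs from the evolution of $O$ under the terms within distance $r$ of its support by at most $C|\mathrm{supp}\,O|\,\|O\|\,e^{-c(r-v|t|)}$.

Hence, for $|t|\le2\varepsilon L$, the operator $\alpha_t(O_i)$ is within $Ce^{-cL}$ of an operator which is supported in the columns $[L/K,KL]$, has the spin flip parity of $O_i$, and does not depend on the boundary interaction.

\emph{Step 2: the sign of the transfer matrix.} Write $\TM=\varsigma e^{-H_\ell}$, where $\varsigma^2=1$ and $\varsigma\Omega_\ell=\Omega_\ell$. For $O=O_i$, the element $O'=\TM^{-1}O\TM=\TM_0^{-1}O\TM_0$ is bounded and supported near $O$. In the strip, at the imaginary time $t=i$,
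\[
\alpha_t(O')=\varsigma O\varsigma,\qquad\alpha^0_t(O')=O .
\]
The function $\alpha_t(O')-\alpha_t^0(O')$ is uniformly bounded for $|\im t|\le2$. As in Step~1, it is $\OO(e^{-cL})$ for real $|t|\le\varepsilon L$. By the two constants theorem, $\|\varsigma O\varsigma-O\|\le Ce^{-c'L}$ uniformly in $\ell$. We may therefore drop all factors $\varsigma$ from the transfer matrix formula for the correlation. Letting $\ell\to\infty$, we get
\[
\cor{\uz}=G_L\Big(\frac{y_2-y_1}L,\dots,\frac{y_m-y_{m-1}}L\Big)+o(1),
\]
where
\[
G_L(\zeta)=L^{n/8}\,\ip\Omega{O_1e^{-L\zeta_1H}O_2\cdots e^{-L\zeta_{m-1}H}O_m\Omega},\qquad\re\zeta_i\ge0 .
\]

\emph{Step 3: uniform bounds.} Let $1\le s\le\varepsilon L$ be an integer. Each entry of $J\TM^sO_i\TM^sJ^*$ is the corresponding positive entry of $J\TM^{2s}J^*$, times the conditional expectation of the spins given the two rows at distance $s$. By~\eqref{eq:onearm}, that expectation is at most $Cs^{-n_i/8}$ in absolute value. Entrywise domination implies domination of norms. Thus, with $H_\ell$ normalized to have lowest eigenvalue zero,
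\[
\|e^{-sH_\ell}O_ie^{-sH_\ell}\|\le Cs^{-n_i/8},
\]
and this extends to all real $0<s\le\varepsilon L$. It follows that
\[
|G_L(\zeta)|\le C\min(1,\re\zeta_1,\dots,\re\zeta_{m-1})^{-n/8}.
\]
For real $\varphi\in C_c^\infty(-\varepsilon,\varepsilon)$, define
\[
G_L^\varphi(\zeta)=\int G_L\big(\zeta_1+i(t_1-t_2),\dots,\zeta_{m-1}+i(t_{m-1}-t_m)\big)\prod_{j=1}^m\varphi(t_j)\,dt_j .
\]
All derivatives of $G_L^\varphi$ obey the same power bound, since they can be moved onto $\varphi$. Integrating them repeatedly in the direction $(1,\dots,1)$ shows that $G_L^\varphi$ and its first derivatives are bounded on the closed region $\re\zeta_i\ge0$, uniformly in $L$.

\emph{Step 4: comparison at real times.} The values of $G_L^\varphi$ at small imaginary arguments are the expectations of
\[
X=\prod_{j=1}^mL^{n_j/8}\int\varphi(t)\,\alpha_{L(t+t_j)}(O_j)\,dt,\qquad|t_j|\le\varepsilon .
\]
Step~3, applied to $2m$ factors, bounds the expectations of $X^*X$ and $XX^*$ in all three states. By Step~1, we may replace $X$, with an error $o(1)$ in norm, by one and the same operator in all three models. This operator is supported in $[L/K,KL]$, and it is spin flip invariant because $n$ is even.

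Truncate its real and imaginary parts at level $N$. This changes each expectation by at most $C/N$. Proposition~\ref{prop:compare} applies to the truncated operators, and letting $N\to\infty$ gives $\sum_k\mu_k\omega^{(k)}(X)\to0$. For $m=1$ this is already the assertion.

\emph{Step 5: continuation.} By Montel's theorem, every subsequence of $\sum_k\mu_kG_L^{(k)}$ has a further subsequence that converges locally uniformly on $\{\re\zeta_i>0\}$, to a function $G$. By Steps~3 and~4, the smeared function $G^\varphi$ extends continuously to the closed region and vanishes at all small imaginary arguments. The reflection principle, in one variable at a time, gives $G^\varphi=0$. Letting $\varphi$ tend to a point mass gives $G=0$. Together with Step~2, this proves the proposition.
\end{proof}

\subsection{Classification of the scaling limits}

\begin{thm}\label{thm:main}
For every boundary interaction $(\Sigma,a,b)$ there is a label $\star\in\{+,-,\free\}$ such that, for all $n$, all distinct $z_1,\dots,z_n$ in the right half-plane and all lattice approximations,
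\[
\lim_{L\to\infty}L^{n/8}\;\EX\big[\sigma_{z_1^L}\cdots\sigma_{z_n^L}\big]=\mathcal C^\star(z_1,\dots,z_n).
\]
If $a$ and $b$ are invariant under the spin flip combined with a permutation of $\Sigma$, then $\star=\free$.
\end{thm}

\begin{proof}
From any sequence $L\to\infty$, extract a subsequence along which the scattering operators of the given model, the plus model and the free model converge. Denote the corresponding numbers by $R$, $R_+$ and $R_\free$. If $R_+=R_\free$, then Proposition~\ref{prop:spins} with coefficients $(0,1,-1)$ contradicts~\eqref{eq:pair}. So $R=\lambda R_++(1-\lambda)R_\free$ for some real $\lambda$. The same proposition gives, along the subsequence,
\[
\cor{\uz}\to\lambda\,\mathcal C^+(\uz)+(1-\lambda)\,\mathcal C^\free(\uz)
\]
for all even configurations and all their lattice approximations.

Apply this to $\underline w\cup(\underline w+is)$ and let $s\to\infty$. Using~\eqref{eq:cluster} in all three models, we get
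\[
\lambda\,\mathcal C^+(\underline w)^2+(1-\lambda)\,\mathcal C^\free(\underline w)^2=\big(\lambda\,\mathcal C^+(\underline w)+(1-\lambda)\,\mathcal C^\free(\underline w)\big)^2 .
\]
By~\eqref{eq:pair}, it follows that $\lambda\in\{0,1\}$.

The value of $\lambda$ does not depend on the subsequence. Indeed, with the approximation $\lfloor L\underline w\rfloor$, the only possible limit points of $\cor{\underline w}$ are $\mathcal C^+(\underline w)$ and $\mathcal C^\free(\underline w)$. If both occurred, they would occur along two sequences $L_j$ and $L_j'$ with $|L_j-L_j'|\le1$. But $\lfloor L_j'\underline w\rfloor$ is also a lattice approximation at scale $L_j$, so the two limits agree. Thus all even correlations converge as $L\to\infty$, either to $\mathcal C^\free$ or to $\mathcal C^+$.

Let $\uz$ and $\uz'$ be odd configurations. Applying~\eqref{eq:cluster} to the even configuration $\uz\cup(\uz'+is)$, we obtain
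\[
\cor{\uz}\cor{\uz'}\to\begin{cases}0&\text{if }\lambda=0,\\ \mathcal C^+(\uz)\,\mathcal C^+(\uz')&\text{if }\lambda=1.\end{cases}
\]
If $\lambda=0$, taking $\uz'=\uz$ shows that the odd correlations tend to zero, and $\star=\free$.

If $\lambda=1$, take for $\uz$ and $\uz'$ one and the same point $z$, with approximations $\lfloor Lz\rfloor$ and $\lfloor L'z\rfloor$, where $|L-L'|\le1$. We find that $|\cor z|\to\mathcal C^+(z)>0$, and that the sign of $\cor z$ is eventually constant. Call this sign $\star$. Taking $\uz'=(z)$ now gives $\cor{\uz}\to\mathcal C^\star(\uz)$ for all odd $\uz$.

Finally, in the spin flip symmetric case the unique Gibbs measure has $\cor z=0$, which leaves only the free limit.
\end{proof}

\section{Conclusions and outlook}

We have derived Cardy's condition $T=\overline T$ from the microscopic dynamics of an arbitrary finite impurity in free fermion leads. For the critical Ising model in the half-plane, we have deduced that the three conformal boundary conditions exhaust the scaling limits of all boundary interactions of the form~\eqref{eq:weight}. For these interactions and for spin correlations, the fixed boundary spins of~\cite{AKP}, together with their Kramers--Wannier dual, thus represent the general case.

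Three questions remain open. First, the symmetry of $b$ makes the transfer matrix self-adjoint, and our method does not cover boundary chains that are not reversible. Second, we have treated one straight boundary, and the corresponding statement for the slit-strip and other domains needs a further localization argument. Third, for more than one channel Theorem~\ref{thm:cardy} shows that all limit points are conformal, but not that the limit point is unique.

\end{document}
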